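\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
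\DeclareMathOperator{\im}{Im}

\title{Long-time Existence of the Teichm\"uller Harmonic Map Flow into Real-analytic Targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Teichm\"uller harmonic map flow of Rupflin and Topping moves a map from a closed surface, together with a hyperbolic metric on that surface, towards a branched minimal immersion. A solution can only cease to exist if a closed geodesic of the domain shrinks to length zero in finite time. This was known to be impossible when the target contains no harmonic spheres.

We show that it is impossible for every closed real-analytic target, for instance a round sphere. There is no restriction on the genus, the initial data or the coupling constant.

We first use a renormalised weighted energy to reduce the claim to a \L ojasiewicz-type estimate for maps from long cylinders. We then prove this estimate in the presence of arbitrary bubble trees, by means of a curve selection lemma for the functions that describe long harmonic necks.
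\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented surface of genus $\gamma\geq2$ and $(N,G)$ a closed Riemannian manifold. To a map $u:M\to N$ and a metric $g$ on $M$ one associates the \emph{energy}
\[
E(u,g)=\int_M e\,dv_g,\qquad e=\tfrac12|du|_g^2 .
\]
For fixed $g$ its gradient flow is the harmonic map flow of Eells and Sampson \cite{ES}. Struwe \cite{Struwe} showed that this flow has a global weak solution, whose only singularities are caused by \emph{bubbles}, that is, nonconstant harmonic maps $S^2\to N$.

Rupflin and Topping \cite{RT} let the metric move as well, within the space $\mathcal M_{-1}$ of hyperbolic metrics (see \cite{DLL} for tori). The resulting \emph{Teichm\"uller harmonic map flow} is
\begin{equation}\label{eq:flow}
\pt u=\tau_g(u),\qquad \pt g=\frac{\eta^2}{4}\re\big(P_g(\Phi(u,g))\big).
\end{equation}
Here $\tau_g(u)$ is the tension field, $\Phi(u,g)$ the Hopf differential, $P_g$ the $L^2$-projection onto holomorphic quadratic differentials, and $\eta>0$ a coupling constant. Along the flow
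\begin{equation}\label{eq:energy}
\frac{dE}{dt}=-\norm{\tau_g(u)}_{L^2}^2-\eta^{-2}\norm{\pt g}_{L^2}^2 ,
\end{equation}
and the nonconstant stationary points are branched minimal immersions.

By work of Rupflin \cite{Rexist}, all initial data give rise to a unique weak solution with non-increasing energy on a maximal interval $[0,T)$. It is smooth away from finitely many times, and $T$ is finite only if the injectivity radius of the domain tends to zero. Whether this \emph{finite-time degeneration} occurs is the basic existence question for the flow. If it does, the surface has to be cut and the flow restarted on the pieces \cite{RTglobal}.

Degeneration is excluded for incompressible maps \cite{RT}, and Rupflin and Topping \cite{RTnonpos} excluded it for targets that admit no bubbles. Huxol \cite{Huxol} studied a rescaled limit of the flow as $\eta\downarrow0$ and asked the corresponding question for that limit. Robertson and Rupflin \cite{RR} showed that bubbles can force degeneration by stretching out the image of a collar. They constructed examples, on cylinders, for both flows. To our knowledge, general long-time existence was not known for any target that admits bubbles, including the round $S^2$.

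We establish two results. The first answers the question for all real-analytic targets.

\begin{thm}\label{thm:main}
Let $M$ be a closed oriented surface of genus $\gamma\geq2$, let $(N,G)$ be a closed real-analytic Riemannian manifold and let $\eta>0$. For all initial data $(u_0,g_0)\in H^1(M,N)\times\mathcal M_{-1}$, the weak solution of \eqref{eq:flow} with non-increasing energy exists on $M\times[0,\infty)$, and
\[
\inf_{0\leq t\leq T}\inj(M,g(t))>0\qquad\text{for every }T<\infty .
\]
\end{thm}

The theorem covers spheres, projective spaces and all other closed locally homogeneous manifolds, as well as a $C^\infty$-dense set of metrics on any closed manifold. For these targets no surgery is needed, and the results of \cite{RT,RTZ,HRT} on the decomposition into branched minimal immersions as $t\to\infty$ apply to the flow on $M$ itself.

We give the proof in Section \ref{sec:flow}. The argument of \cite{RTnonpos} bounds the energy weighted by $\inj^{-2}$. No such bound holds if a bubble sits in the middle of a shrinking collar, so we subtract the contribution of the energy $E_*$ that is lost down the collar. We then need to know that the bubbles store very little energy above the level $E_*$. This is our second result. For a map $u$ from a cylinder with coordinates $(s,\theta)$, let $\tau_0$ be its tension with respect to $ds^2+d\theta^2$, and put
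\[
\alpha(s)=\int_{S^1}|u_s|^2-|u_\theta|^2\,d\theta,\qquad
\beta(s)=-2\int_{S^1}\langle u_s,u_\theta\rangle\,d\theta,\qquad
\vartheta(s)=\int_{S^1}|u_\theta|^2\,d\theta .
\]
The energy of $u$ on $I\times S^1$ is then $E(u;I)=\int_I(\frac12\alpha+\vartheta)\,ds$.

\begin{thm}\label{thm:cyl}
Let $(N,G)$ be a closed real-analytic Riemannian manifold, $E_*\geq0$ and $\eps>0$. There are $\eps_1>0$ and $C<\infty$ such that for all $L>0$ and $R\geq1$, every smooth map $u:[-L-R,L+R]\times S^1\to N$ of energy at most $E_*+\eps_1$ satisfies
\[
E(u;[-L,L])\leq E_*+\frac12\int_{-L}^L|\alpha|\,ds
+\eps\Big(\int_{-L-R}^{L+R}|\alpha|\,ds+R^{1/2}\norm{\tau_0}_{L^2}\Big)+\frac CR .
\]
\end{thm}

The term $\frac12\int|\alpha|$ accounts for the energy of geodesic necks, and the size of its coefficient matters in our application. The estimate belongs to the family of \L ojasiewicz inequalities that began with Simon \cite{Simon}. In the presence of bubbling, such inequalities were proved for maps between round two-spheres by Topping \cite{Topping} and Waldron \cite{Waldron}. For analytic targets they were proved near a single bubble by Rupflin \cite{Rloj} and by Rupflin, Waldron and Woodward \cite{RWW}; see \cite{Rlow} for certain pairs of spheres. We have to allow any number of bubbles, joined by necks of any length. Section \ref{sec:curve} develops a tool for this, and Theorem \ref{thm:cyl} is proved in Section \ref{sec:cyl}.

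\begin{rmk}
Analyticity enters Section \ref{sec:flow} only through Theorem \ref{thm:cyl}. Its role is to exclude bubbles that lower their energy along an infinitely long path in $N$, as in Topping's winding examples \cite{Twind}. We make no claim about general smooth targets, and we do not exclude bubbling of the map or degeneration at infinite time. Our constants are not effective. It would be interesting to find a lower bound on the injectivity radius that survives the rescaled limit of \cite{Huxol}.
\end{rmk}

\section{Ruling out Degeneration}\label{sec:flow}

In this section we deduce Theorem \ref{thm:main} from Theorem \ref{thm:cyl}. Suppose that the maximal time $T$ is finite. By \cite[Proposition 1.3]{RTglobal} there is an interval $[t_0,T)$ on which the flow is smooth and a simple closed geodesic in a fixed homotopy class has length $\ell(t)\to0$. We increase $t_0$ whenever convenient. Constants do not depend on $t$ or on the parameter $\mu$ introduced below.

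\subsection{Behaviour of the metric on the collar}

On the collar around this geodesic we have $g=\rho^2(ds^2+d\theta^2)$, see Lemma \ref{lem:collar}. We write $\tau=\tau_g(u)=\rho^{-2}\tau_0$ and
\[
m=\min\rho^2=\Big(\frac{\ell}{2\pi}\Big)^2,\qquad y=\rho^2-m,\qquad \Lambda=\log\frac1\ell,\qquad \Upsilon=1+\norm{\pt g}_{L^2}^2 .
\]
By \eqref{eq:energy}, $\Upsilon$ is integrable on $[t_0,T)$. Fix a small universal $\delta_0>0$ and let $A$ be the part of the collar where $\rho^2\leq2\delta_0$. Integrals in $s$ are over $A$ unless stated otherwise, and $\pt$ is taken at a fixed point of $M$.

\begin{lemma}\label{lem:metric}
There is $b=b(t)\in\mathbb C$ such that on $A$, with $z=s+i\theta$,
\[
\pt g=\re\big((b+O(\rho^4))dz^2\big),\qquad m'=-\re b,\qquad |\pt y|\leq C\rho^2 .
\]
Moreover $|b|\leq C\ell$, $|b|^2\leq C\ell^3\Upsilon$, and
\begin{equation}\label{eq:b}
b=\frac{\eta^2\ell^3}{32\pi^5}\Big(\int(\alpha+i\beta)\rho^{-2}ds+O(1)\Big).
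\end{equation}
\end{lemma}

\begin{proof}
Write $\pt g=\re\Psi$ with $\Psi$ holomorphic. On the collar $\Psi=(b+\omega)dz^2$, where $\omega$ has mean zero on each circle. By \cite[Proposition 4.10]{RTnonpos}, $P_g$ is bounded on $L^1$ uniformly in $g$, so $\norm\Psi_{L^1}\leq C$. This gives $|b|\leq C\ell$ and, by Fourier expansion, $|\omega|\leq Ce^{-1/\rho}$ on $A$. Since $b\,dz^2$ is orthogonal to $\omega\,dz^2$ and $\int\rho^{-2}ds\geq c\ell^{-3}$, we also have $|b|^2\leq C\ell^3\Upsilon$. The first variation of length gives $\ell'=-2\pi^2\re b/\ell$, which means $m'=-\re b$.

By \cite[Lemma 2.2]{RTnonpos}, a family of hyperbolic metrics with velocity $\re P_g(\Psi_0)$, for any quadratic differential $\Psi_0$, satisfies
\[
\ell'=-\frac{\ell^2}{16\pi^3}\re\langle\Psi_0,dz^2\rangle_{L^2(\text{collar})}+O(\ell^2\norm{\Psi_0}_{L^1}).
\]
Applying this to $\Psi_0=\frac{\eta^2}4\Phi$ and to $-i\Psi_0$ gives \eqref{eq:b}.

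Finally, let $l$ be the length of the geodesic loop around the collar based at a point of $A$. Then $\rho=\ell\sinh(l/2)/(2\pi\sinh(\ell/2))$ at this point. Along the loop $\rho$ changes by a factor $1+O(\rho)$, and the tangent makes an angle $O(\rho)$ with $\partial_\theta$. Hence
\[
\pt\log l=\tfrac12\rho^{-2}\big(-\re b+O(\rho|b|+\rho^4)\big),\qquad
\pt\log\rho=(1+O(\rho^2))\,\pt\log l+O(|b|).
\]
As $|b|\leq C\rho$, we obtain $\pt(\rho^2)=-\re b+O(\rho^2)$.
\end{proof}

We split the integral in \eqref{eq:b} into a main part and an error,
\[
P=\int\alpha_+\rho^{-2}ds,\qquad Z=\int(\alpha_-+|\beta|)\rho^{-2}ds .
\]
Let $\cA$ be the set from Lemma \ref{lem:angular} for the whole collar, and let $\norm{\tau/\rho}$ denote the $L^2(g)$-norm over the collar. Since $1/\rho$ is $1$-Lipschitz in $s$ and bounded below, that lemma implies
\begin{equation}\label{eq:angular}
\int_B\vartheta\rho^{-4}ds\leq C\int_Be^{-\dist(s,\cA)}\rho^{-4}ds+C\norm{\tau/\rho}^2
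\qquad\text{if }\dist(B,\cA)\geq1 .
\end{equation}
The next estimate is a variant of \cite[Lemma 2.1]{RR}.

\begin{lemma}\label{lem:Z}
We have $Z\leq C\Lambda(1+\norm{\tau/\rho})$.
\end{lemma}

\begin{proof}
Put $\psi=\alpha_-+|\beta|$, so that $\psi^2\leq C\vartheta\,(\frac12\alpha+\vartheta)$. Let $B$ be the part of the collar at distance at least $4\Lambda$ from $\cA$. The Cauchy--Schwarz inequality and \eqref{eq:angular} give
\[
\int_B\psi\rho^{-2}ds\leq C(1+\norm{\tau/\rho}).
\]
By the energy bound, the complement of $B$ has measure at most $C_1\Lambda$. Let $s$ be in this complement.

If $1/\rho(s)\geq C_2\Lambda$ with $C_2$ large, the interval $I$ of radius $C_1\Lambda+1$ around $s$ lies in the collar, $\rho$ is comparable to $\rho(s)$ on $I$, and $|I\cap B|\geq1$. The identities
\begin{equation}\label{eq:hopf}
\alpha'=2\int_{S^1}\langle\tau_0,u_s\rangle\,d\theta,\qquad \beta'=-2\int_{S^1}\langle\tau_0,u_\theta\rangle\,d\theta
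\end{equation}
bound the oscillation of $\psi$ on $I$ by $C\rho(s)^2\norm{\tau/\rho}$. Hence $\psi\rho^{-2}\leq C(1+\norm{\tau/\rho})$ at $s$.

The remaining points form two intervals of length at most $C\Lambda$ at the ends of the collar. Starting from the inner endpoint of such an interval, where $\rho$ is smallest, \eqref{eq:hopf} gives the same bound on the whole interval. Integrating over the complement of $B$ proves the claim.
\end{proof}

\subsection{Evolution of a renormalised energy}

The energy lost down the collar is
\[
E_*=\inf_{\delta>0}\,\limsup_{t\uparrow T}E\big(u(t);\{\rho^2\leq\delta\}\big).
\]
Let $k(t)=e^{K(t-T)}$, with $K$ chosen in the next proof and $t_0$ so large that $k\geq5/6$. For small $\mu\geq m/16$ we define a Lipschitz weight on $M$ by
\[
w=\frac1{\max\big\{\frac54\mu,\ k\min(y+\mu,\delta_0)\big\}},
\]
where $y=\infty$ outside $A$. We call the set on which $w=4/(5\mu)$ the \emph{core}. It contains $\{y\leq\mu/4\}$ and is contained in $\{y\leq\mu/2\}$. Set
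\[
I(t,\mu)=\int_Mew\,dv_g-\frac{4E_*}{5\mu},\qquad \cD=\int_M|\tau|^2w\,dv_g .
\]
On the collar $c(m/\mu)\rho^{-2}\leq w\leq C\rho^{-2}$, so Lemma \ref{lem:Z} gives
\begin{equation}\label{eq:ZD}
\frac m\mu(1+Z)^2\leq C\Lambda^2(1+\cD).
\end{equation}

\begin{lemma}\label{lem:evol}
The derivative of $I$ at fixed $\mu$ satisfies
\begin{equation}\label{eq:evol}
\pt I\leq-\tfrac13\cD-\tfrac12\re b\int\alpha\rho^{-2}w\,ds+C\Upsilon
\qquad\text{and}\qquad \pt I\leq C\mu^{-1/2}\Upsilon .
\end{equation}
\end{lemma}

\begin{proof}
The flow preserves $dv_g$, so
\[
\pt I=-\cD-\int_M\langle\tau,du(\nabla w)\rangle+\int_Me\,\pt w-\frac12\int_M\langle\pt g,du\otimes du\rangle w .
\]
On the core $w$ is constant. Elsewhere $|\nabla w|\leq Cw$ and, by Lemma \ref{lem:metric}, $\pt w\leq(C-K)w$. For large $K$ the first three terms therefore add up to at most $-\frac12\cD$.

In the last term write $w=w_\infty+(w-w_\infty)$, where $w_\infty$ is the constant value of $w$ outside $A$. The constant contributes $-w_\infty\eta^{-2}\norm{\pt g}^2_{L^2}\leq0$. By Lemma \ref{lem:metric} the rest equals
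\[
-\frac12\int(\alpha\re b+\beta\im b)\rho^{-2}(w-w_\infty)\,ds+O(1).
\]
By \eqref{eq:b}, the part containing $w_\infty$ is $O(|b|^2\ell^{-3}+|b|)=O(\Upsilon)$. Since $|\im b|\leq C\ell^3(1+Z)$ and $w\leq1/\mu$, the remaining term with $\beta$ is at most
\begin{equation}\label{eq:twist}
C\ell^3\mu^{-1}(1+Z)^2\leq C\ell\Lambda^2(1+\cD).
\end{equation}
As $\ell\Lambda^2\to0$, this proves the first inequality.

For the second we estimate $Y=-\frac12\re b\int\alpha\rho^{-2}w\,ds$. If $\re b\leq0$, then \eqref{eq:b} gives $P\leq Z+C$ and $|\re b|\leq C\ell^3(1+Z)$, so $Y$ is bounded by \eqref{eq:twist}. Let $\re b>0$ and $Q=\int\alpha_+\rho^{-2}w\,ds$. Then $Y\leq\frac12\re b\,(Z/\mu-Q)$, and we may assume $Q\leq Z/\mu$. In that case
\[
P^2\leq Q\int\alpha_+\rho^{-2}w^{-1}ds\leq C\frac\mu mQ\leq C\frac Zm .
\]
Hence $Y\leq C\ell^3(1+P)Z/\mu$ is bounded by the sum of \eqref{eq:twist} and
\[
C\frac m\mu Z^{3/2}\leq C\Big(\frac m\mu\Big)^{1/4}\Lambda^{3/2}(1+\cD)^{3/4}\leq\frac{1+\cD}{10}+C\Lambda^6\frac m\mu .
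\]
The last term is at most $C\Lambda^6\ell\mu^{-1/2}\leq C\mu^{-1/2}$.
\end{proof}

\begin{cor}\label{cor:lower}
If $m\leq16\mu$ on $[t,T)$, then $I(t,\mu)\geq-C\mu^{-1/2}$.
\end{cor}

\begin{proof}
The core contains $\{\rho^2\leq\mu/4\}$, so $\limsup_{t'\uparrow T}I(t',\mu)\geq0$ by the definition of $E_*$. Now integrate the second inequality in \eqref{eq:evol}.
\end{proof}

\subsection{Long-time existence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu(t)=\sup_{[t,T)}m$. This function is positive, locally Lipschitz and non-increasing, and it tends to zero. Put
\[
\lambda=-\mu'/\mu\geq0,\qquad W(t)=\sqrt{\mu(t)}\,I(t,\mu(t)).
\]
We claim that for almost all $t$ close to $T$
\begin{equation}\label{eq:goal}
W'\leq-c\lambda^2+C\Upsilon .
\end{equation}
Since $W\geq-C$ by Corollary \ref{cor:lower}, this implies $\int^T\lambda^2dt<\infty$. Then $\log\mu$ stays bounded, which is a contradiction.

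Where $\lambda=0$, the claim follows from Lemma \ref{lem:evol}. At almost every other time we have $\mu=m$ and $\re b=-m'=\lambda m$, and we now consider such a time. Let $\eps>0$ be a small number to be chosen. Take $\eps_1$ from Theorem \ref{thm:cyl}, with $3\eps_1$ less than the constant $\eps_0$ of Lemma \ref{lem:angular}. Choose $\delta<\delta_0$ and $t_0$ so that $E(u(t);\{\rho^2\leq\delta\})\leq E_*+\eps_1$ for $t\geq t_0$. Constants depending on these choices are written $C_\eps$.

\emph{Outside the core.} We apply Corollary \ref{cor:lower} with $m/16$ in place of $\mu$. The corresponding weight, divided by its maximum, is at most $\frac12$ where $y\geq m/8$, and at most $Cm/\delta$ outside $\{\rho^2\leq\delta\}$. Thus
\[
E_*-C\sqrt m\leq E_*+\eps_1-\tfrac12E\big(u;\{\tfrac98m\leq\rho^2\leq\delta\}\big)+Cm/\delta ,
\]
and the energy on $\{\frac98m\leq\rho^2\leq\delta\}$ is less than $\eps_0$. Let $B$ be the complement of the core in $A$. There $\rho^2\geq\frac54m$, so $B$ has distance at least $c/\ell$ in $s$ from $\{\rho^2\leq\frac98m\}$. We use \eqref{eq:angular} on $B\cap\{\rho^2\leq\delta/4\}$ and the energy bound on the rest of $B$, and get
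\begin{equation}\label{eq:outer}
\int_B\vartheta\rho^{-4}ds\leq C_\eps+C\cD .
\end{equation}
Put $F=E(u;\text{core})-E_*$. Differentiating the weight gives
\[
\mu'\,\partial_\mu I\leq\frac{4\lambda}{5m}F+\lambda m\int_B(\tfrac12\alpha+\vartheta)\rho^{-2}w\,ds .
\]
When we add this to the first inequality in \eqref{eq:evol}, the integrals of $\alpha$ over $B$ cancel. The term with $\vartheta$ is $o(1)(1+\cD)$, by \eqref{eq:outer} and because $\lambda m\leq C\ell$. Now $W'=-\frac12\lambda W+\sqrt m\,(\pt I+\mu'\partial_\mu I)$. With $D=\sqrt m\,\cD$ we obtain
\begin{equation}\label{eq:W}
W'\leq-\frac D4-\frac{\lambda\sqrt m}2\int_{M\setminus\text{core}}ew\,dv_g
+\frac{2\lambda}{5\sqrt m}\Big(F-\int_{\text{core}}\alpha\,\frac m{\rho^2}\,ds\Big)+C\Upsilon .
\end{equation}

\emph{On the core.} We apply Theorem \ref{thm:cyl} on $\{\rho^2\leq4m\}$, with the core as $[-L,L]\times S^1$. Here $R$ is comparable to $m^{-1/2}$ and $\norm{\tau_0}_{L^2}^2\leq Cm^2\cD$. Hence
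\[
F\leq\frac12\int_{\text{core}}|\alpha|\,ds+C\eps\big(m(P+Z)+\sqrt{mD}\big)+C_\eps\sqrt m .
\]
On the core $\frac23\leq m/\rho^2\leq1$, so the bracket in \eqref{eq:W} is at most
\[
-\frac16\int_{\text{core}}\alpha_+\,ds+CmZ+C\eps\big(mP+\sqrt{mD}\big)+C_\eps\sqrt m .
\]
We also have
\[
P\leq\frac1m\int_{\text{core}}\alpha_+\,ds+C\int_{M\setminus\text{core}}ew\,dv_g,\qquad
\sqrt m\,Z=o(1)(1+\sqrt D),
\]
the latter by \eqref{eq:ZD}. For small $\eps$ it follows that
\[
W'\leq-\tfrac14D+\lambda\big(-c\sqrt m\,P+C\eps\sqrt D+C_\eps\big)+C\Upsilon .
\]
Finally, \eqref{eq:b} gives $\lambda\leq C\sqrt m\,(1+P)$. We fix $\eps$ small and obtain \eqref{eq:goal} from Young's inequality.
\end{proof}

\section{A Curve Selection Lemma}\label{sec:curve}

The classical \L ojasiewicz inequality can be proved by replacing a sequence of counterexamples by an analytic curve of counterexamples, and differentiating along the curve. In this section we provide such curves for the functions that arise from necks. A neck of length $S$ produces expansions in powers of $S$ and $e^{-cS}$, which we do not claim to converge. Moreover, the lengths of different necks may grow at unrelated rates.

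The substitute for convergence is Ilyashenko's Phragm\'en--Lindel\"of argument \cite{Il}. It was extended to several variables without logarithmic terms in \cite{KRS}, and to larger algebras in one variable in \cite{Sp}. The elimination procedure follows the pattern of \cite{BM,LR,RS}. The idea of ordering the scales of a given sequence and expanding on nested complex domains appears in \cite{OAI}. We prove everything that we need.

\subsection{Towers of scales}

All Banach spaces in this section are complexifications of real ones. All maps are holomorphic and real at real points, and they may take values in a Banach space. We pass to subsequences without comment.

\begin{defn}\label{def:tower}
A \emph{tower} of height $0$ has one \emph{ordinary coordinate} $y$ in a Banach space. We put $X_0=1$ and $D_{r,C}=\{\norm y<r\}$. The class $\cR_0^r$ consists of the maps on this ball that are bounded on all smaller balls.

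A tower $\cT=\cT_h$ of height $h$ arises from a tower $\cT_{h-1}$ by adding a \emph{scale} $X_h$ of one of two kinds. A \emph{free} scale is a new complex coordinate. A \emph{tied} scale is a function $X_h=e^{L+b}$, where $b\in\cR_{h-1}$ is bounded and $L$ is a \emph{form}, meaning a real linear combination of the scales $X_1,\dots,X_{h-1}$. Consider the points over the previous $D_{r,C}$ at which $\re X_h>C\re X_{h-1}$. The new $D_{r,C}$ is the union of those components of this set that contain real points. A map $f$ lies in $\cR_h^r$ if for all $r'<r$ and $M$ there are $C$ and a finite sum with
\begin{equation}\label{eq:expansion}
f=\sum_ae^{-aX_h}f_a+O(e^{-M\re X_h})\quad\text{on }D_{r',C},\qquad a\in\R,\quad f_a\in\cR_{h-1}^r .
\end{equation}
We write $\cR=\cR_h=\bigcup_{r>0}\cR_h^r$. Every tower is equipped with a sequence of real points $p_n$ along which $y\to0$ and all ratios $R_i=X_i/X_{i-1}$ tend to infinity.
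\end{defn}

Identities and estimates in $\cR$ are meant on $D_{r,C}$ for small $r$ and large $C$. In each construction below $r$ is decreased only finitely often, and never depending on $M$. The class $\cR$ is closed under sums and products. It contains the tied scales and all \emph{monomials} $e^L$, where $L$ is a form in $X_1,\dots,X_h$, and each of its elements is $O(e^{K\re X_h})$ for some $K$. The \emph{leading term} of a form is its nonzero term of highest index, and the form is \emph{positive} if the coefficient of this term is positive. Note that $X_1$ is always free.

\begin{lemma}\label{lem:room}
Let $h\geq1$, $\eps>0$, $r'<r$ and $C$ be given. If $C'$ is large, every point within distance $e^{-\eps\re X_h}$ of a point of $D_{r',C'}$ lies in $D_{r,C}$, and the scales at the two points differ by at most $e^{-\eps\re X_h/2}$. The class $\cR_h^r$ is closed under differentiation.
\end{lemma}

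\begin{proof}
We use induction on $h$. The segment between the two points projects into the domain of $\cT_{h-1}$. The derivatives of all scales lie in $\cR_{h-1}$, so they are $O(e^{K\re X_{h-1}})$, and $\re X_{h-1}<\re X_h/C'$. This gives the first claim. Cauchy's estimate on these balls then allows us to differentiate \eqref{eq:expansion}.
\end{proof}

\begin{prop}\label{prop:lead}
Every nonzero $f\in\cR$ has the form $f=e^L\big(f_*(y)+O(e^{-c\re X_1})\big)$ with a nonzero germ $f_*$. If $h\geq1$ and $f$ is bounded, there is a unique $f^\flat\in\cR_{h-1}$ with $f-f^\flat=O(e^{-c\re X_h})$ for some $c>0$, and $f^\flat$ is bounded.
\end{prop}

For $h=0$ the error term is absent. Iterating $\flat$, a bounded $f$ has \emph{truncations} $f^{(i)}\in\cR_i$, and we call $\bar f=f^{(0)}$ its \emph{reduction}. By Lemma \ref{lem:room},
\begin{equation}\label{eq:trunc}
f^{(i)}-f^{(i-1)}\text{ and each of its derivatives are }O(e^{-c\re X_i}).
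\end{equation}
So derivatives of bounded elements are bounded, and differentiation commutes with truncation. If $H$ is holomorphic near $\bar f(0)$, then $H\circ f\in\cR$, by Taylor expansion at $f^\flat$ and induction. We call a bounded $f$ \emph{small} if $\bar f(0)=0$.

\begin{proof}
We argue by induction on $h$, so \eqref{eq:trunc} is available in $\cR_{h-1}$.

\emph{Step 1: real curves.} Let $X_i$ be tied, and let $j$ be the preceding tied index, or $j=0$ if there is none. Then
\begin{equation}\label{eq:ratio}
R_i=e^{L+b}\prod_{j<k<i}R_k^{-1}
\end{equation}
with $b$ bounded. The form $L$ is positive, since $X_i/X_j\to\infty$ along $p_n$. Fix a real $y$ and numbers $c_k\in[\frac12,2]$, and define a \emph{standard curve} by setting $R_k=c_ke^x$ for all free $k$. On it
\[
Q_i:=\log R_i=P_i+b_i ,
\]
where $b_i\in\cR_{i-1}$ is bounded and $P_i$ is a linear combination of $x,X_1,\dots,X_{i-1}$ whose last nonzero coefficient is positive. In particular all $R_i\to\infty$ as $x\to\infty$. These curves fill an open set of real points.

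For large $C'$, every real point of $D_{r,C'}$ can be joined within $D_{r,C}$ to the end of a standard curve. To do this, lower the free ratios $R_k$ to $C'$ one at a time, in order of decreasing $k$, and then raise them simultaneously. Let $l$ be the leading index of $L$ in \eqref{eq:ratio}. As long as $k>l$, the value of $L$ does not change, so $R_i$ decreases at most by a bounded factor. Afterwards all ratios $R_k$ in \eqref{eq:ratio} are at most $X_l$, so $R_i\geq e^{cX_l}X_l^{-h}$ is large.

\emph{Step 2: complex extension.} We claim that a standard curve can be parametrised holomorphically by $t=X_h$ on a half-plane $\re t>t_1$, with its projection to $\cT_{h-1}$ in $D_{r,C}$, and with $X_{h-1}=o(|t|)$. This is clear for $h=1$, so let $h\geq2$.

Put $x=x_0+iv$ with $x_0$ large, and $\theta_i=\im\log X_i=\im(Q_1+\dots+Q_i)$. Primes denote derivatives in $x$, and $o(1)$ refers to $x_0\to\infty$. We increase $v$ from $0$ as long as
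\begin{itemize}
\item[(a)] $\theta_h<\pi/2$,
\item[(b)] $\re Q_i'>\frac12\max(1,|Q_i'|)$ for all $i$,
\item[(c)] the projection to $\cT_{h-1}$ lies in $D_{r,C}$,
\end{itemize}
and we show that (a) is the first to fail. The same computation, by induction on $i$, gives (b) at $v=0$.

Under these conditions $v=\theta_1\leq\dots\leq\theta_{h-1}\leq\theta_h-v/2$, so $v\leq\pi/3$. Each $Q_i$ has moved by at most $\pi$, so all $|R_i|$ remain large. By (b) and $X_k'=X_k(Q_1'+\dots+Q_k')$,
\begin{equation}\label{eq:speeds}
1\ll|X_1'|\ll\dots\ll|X_h'| .
\end{equation}
Induction on $k$ gives $|X_k'|\leq e^{K(x_0+\re X_{k-1})}$. For large $C$, this and \eqref{eq:trunc} give
\begin{equation}\label{eq:bprime}
b_i'=O(e^{-c\re X_1}).
\end{equation}
For free $i$ we have $Q_i'=1$. For tied $i$, let $aX_k$ be the leading term of $P_i$, so that $Q_i'=(1+o(1))aX_k'$. Then $|(\log X_k)'|=o(\re Q_i')$, and hence $\theta_k=o(1)$. Induction on $i$ now shows
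\[
\arg Q_i'=o(1),\qquad 1\leq|Q_i'|\leq K(\re Q_i)^2 ,
\]
so (b) persists. For $j<h$ we have $\cos\theta_j\geq\sin(v/2)$ and $\theta_j-\theta_{j-1}\leq Kv(\re Q_j)^2$. Thus $\cos\theta_{j-1}\leq K'(\re Q_j)^2\cos\theta_j$, and
\[
\frac{\re X_j}{\re X_{j-1}}\geq\frac{e^{\re Q_j}}{K'(\re Q_j)^2}>2C .
\]
So (c) persists as well.

The case $v<0$ is symmetric. Each level set of $\theta_h$ with value in $(-\frac\pi2,\frac\pi2)$ is therefore a graph over $x_0$, and along it $|X_h|$ increases to infinity. This proves the claim.

\emph{Step 3: conclusion.} Suppose that in every expansion \eqref{eq:expansion} of $f$ the coefficients with $a<M$ vanish. Fix $r$ and $C$ such that $f$ is bounded on $D_{r,C}$. For $\re w>t_1+1$ and $t_1$ large, the map $t\mapsto w+CX_{h-1}(t)$ sends $\{\re t>t_1,\ |t|<2|w|\}$ into a compact subset of itself. It thus has a unique fixed point $t(w)$, which is holomorphic in $w$. The corresponding point lies in $D_{r,C}$. So $f(t(w))$ is bounded on a half-plane, and it is $O(e^{-Mw})$ on the real axis for every $M$. By the Phragm\'en--Lindel\"of principle it vanishes. Step 1 and the identity theorem give $f=0$.

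If $f\neq0$, we therefore have $f=e^{-aX_h}(f_a+O(e^{-c\re X_h}))$ with $f_a\neq0$, and the first claim follows by induction. If $f$ is bounded, evaluation on a standard curve with $f_*(y)\neq0$ shows that $L$ is not positive. We take $f^\flat=f_0$ if $a=0$, and $f^\flat=0$ if $a>0$. The same evaluation shows that no nonzero element of $\cR_{h-1}$ is $O(e^{-c\re X_h})$.
\end{proof}

\subsection{Changing the tower}

\begin{defn}
A \emph{morphism} $\pi:\cT'\to\cT$ is a map with $\pi(p_n')=p_n$ such that $y\circ\pi$ is a small element of $\cR'$ and, for $i=1,\dots,h$ in turn,
\[
X_i\circ\pi=L_i'+b_i'
\]
with a form $L_i'$ and a bounded $b_i'\in\cR'$. If $X_i$ is tied, $L_i'$ may involve only tied scales.
\end{defn}

The forms $L_i'$ are positive and their leading indices increase strictly. So $\pi$ maps a suitable domain of $\cT'$ into any given domain of $\cT$.

\begin{lemma}\label{lem:pullback}
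If $\pi$ is a morphism and $f\in\cR$, then $f\circ\pi\in\cR'$. In particular morphisms can be composed.
\end{lemma}

\begin{proof}
We replace the condition $\pi(p_n')=p_n$ by the property of the $L_i'$ just noted, and use induction on the height $h'$ of $\cT'$. The case $h'=0$ is trivial. Let $X'$ be the top scale of $\cT'$, and let $k\in\{h-1,h\}$ be the number of forms $L_i'$ that do not involve $X'$. Apply $\flat$ to $y\circ\pi$, and to $b_i'$ for the free $i\leq k$. This defines a map $\pi^\flat$ on $\cT'_{h'-1}$. We claim for $i=0,\dots,k$ that
\begin{itemize}
\item[(1)] $\pi^\flat$ is a morphism into $\cT_i$, in the present sense;
\item[(2)] for $f\in\cR_i$ we have $f\circ\pi\in\cR'$ and $f\circ\pi-f\circ\pi^\flat=O(e^{-c\re X'})$.
\end{itemize}
Claim (1) is clear for $i=0$. It implies (2): by induction on $h'$ all derivatives of $f$ pull back under $\pi^\flat$ to $\cR'_{h'-1}$, and Lemma \ref{lem:room} allows Taylor expansion at $\pi^\flat$ to any order. Claim (2) implies (1) for $i+1$. Indeed, if $X_{i+1}$ is tied, then $X_{i+1}\circ\pi^\flat-L'_{i+1}-(b'_{i+1})^\flat$ lies in $\cR'_{h'-1}$ and is $O(e^{-c\re X'})$, so it vanishes. If $k=h$ we are done. Otherwise we substitute $\pi$ into \eqref{eq:expansion}.
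\end{proof}

\begin{lemma}\label{lem:adjoin}
Let $\cT$ be a tower.
\begin{enumerate}
\item For any real sequence $Z_n$ there is a morphism $\cT'\to\cT$, where $\cT'$ has one more coordinate, and a function $Z$ with $Z(p_n')=Z_n$. It has the form $Z=L+c+y_0$ with a new ordinary coordinate $y_0$, or $Z=L\pm X$ with a new free scale $X$. Here $L$ is a form in the old scales and $c$ is a constant.
\item Let $F=e^{L+b}$, with $b$ bounded, tend to infinity along $p_n$ faster than every tied scale. Then there is a morphism $\cT'\to\cT$ under which $F=X+\text{small}$, where $X$ is the only new tied scale. The towers have the same number of coordinates.
\end{enumerate}
In both cases the old ordinary coordinates are kept, and reductions are unchanged.
\end{lemma}

\begin{proof}
1. If $Z_n/X_i(p_n)$ has a finite nonzero limit $a$, subtract $aX_i(p_n)$, and repeat. After at most $h$ steps the remainder either converges, or tends to $\pm\infty$ and is comparable to no scale. In the first case we add an ordinary coordinate. In the second we insert a free scale at the appropriate height, and pull back the higher tied scales by Lemma \ref{lem:pullback}.

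2. Let $X_1,\dots,X_k$ be the scales that are $o(F)$ along $p_n$. The form $L$ involves only these, and all other scales are free. Add the tied scale $X=e^{L+b^{(k)}}$ to $\cT_k$, and then adjoin the sequences $X_{k+1}(p_n),\dots,X_h(p_n)$ by part 1. The difference $F-X=X(e^{b-b^{(k)}}-1)$ is small by \eqref{eq:trunc}.
\end{proof}

\begin{lemma}\label{lem:ift}
Let $y=(y_1,y_2)$, and let $H\in\cR$ be small, with $\partial_{y_1}\bar H(0)$ invertible and $H(p_n)=O(e^{-cX_h(p_n)})$. Then deleting $y_1$ from the coordinates and from $p_n$ gives a tower $\cS$ of height $h$ with a sequence $\hat p_n$, and there is a small $\varphi\in\cR(\cS)$ such that:
\begin{enumerate}
\item the graph $y_1=\varphi$ is a morphism $\cS\to\cT$ on which $H=0$;
\item each scale pulls back to a scale of the same kind plus a small term;
\item $\norm{y_1(p_n)-\varphi(\hat p_n)}$ is comparable to $\norm{H(p_n)}$.
\end{enumerate}
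\end{lemma}

\begin{proof}
For $h=0$ this is the implicit function theorem. In general, apply the induction hypothesis to $H^\flat$, and call the result $\varphi^\flat$. Add a top scale $\hat X$, namely $X_h$ if this is free, and its restriction to the graph of $\varphi^\flat$ otherwise. The point $p_n$ is within $O(e^{-cX_h})$ of that graph. So $\hat X(\hat p_n)=X_h(p_n)+o(1)$ by Lemma \ref{lem:room}, and we have a tower $\cS$.

Let $A=\partial_{y_1}H^\flat(\varphi^\flat,\cdot)$, which has a bounded inverse in $\cR(\cS)$. Both $H(\varphi^\flat,\cdot)$ and $\partial_{y_1}H(\varphi^\flat,\cdot)-A$ are $O(e^{-c\re\hat X})$. For small $\eps>0$, the map
\[
z\mapsto z-A^{-1}H(\varphi^\flat+z,\cdot)
\]
is therefore a contraction of the ball $\norm z\leq e^{-\eps\re\hat X}$, with Lipschitz constant $O(e^{-\eps\re\hat X})$. Its iterates starting at $0$ lie in $\cR(\cS)$, by Taylor expansion at $\varphi^\flat$ and Lemma \ref{lem:pullback}. They approximate the fixed point $z$ to every order, so $\varphi=\varphi^\flat+z\in\cR(\cS)$. Taylor expansion of the tied scales gives the second claim. The third holds because $H$ is uniformly bi-Lipschitz in $y_1$ on these balls.
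\end{proof}

\subsection{Constructing the curve}

From now on towers have finitely many scalar coordinates, whose number is the \emph{dimension}. A \emph{modification} is a morphism $\cT'\to\cT$ with $\dim\cT'\leq\dim\cT$, such that each tied scale of $\cT'$ is comparable along the sequence to a tied scale of $\cT$.

\begin{prop}\label{prop:mono}
Given finitely many scalar functions in $\cR$, there is a modification after which each of them is zero or of the form $\pm e^{L+b}$ with $b$ bounded.
\end{prop}

\begin{proof}
Morphisms preserve this form, so it is enough to treat one function $f\neq0$. After division by a monomial, $f$ is bounded and $\bar f\neq0$. Let $\nu$ be the order of vanishing of $\bar f$ at $0$. We use induction on the dimension and then on $\nu$. For $\nu=0$ there is nothing to prove.

After a linear change of the ordinary coordinates, $\partial_{y_1}^\nu\bar f(0)\neq0$. Put $H=\partial_{y_1}^{\nu-1}f$. If $H(p_n)=0$, Lemma \ref{lem:ift} gives a modification of lower dimension, and we are done. Otherwise let $j\geq0$ be the largest index with $X_j=O(|\log|H||)$ along $p_n$. Then $H^{(j)}(p_n)/H(p_n)\to1$, and Lemma \ref{lem:ift} applies to $H^{(j)}$ on $\cT_j$. It gives $\cS$ and $\varphi$, and $z_n=y_1(p_n)-\varphi(\hat p_n)$ is comparable to $H(p_n)$ in absolute value. The functions
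\[
c_k=\tfrac1{k!}\,\partial_{y_1}^kf^{(j)}(\varphi,\cdot)\in\cR(\cS),\qquad0\leq k\leq\nu ,
\]
satisfy $c_{\nu-1}=0$ and $\bar c_\nu(0)\neq0$. Since $\dim\cS<\dim\cT$, a modification of $\cS$ puts all of them in the required form.

Next adjoin $Z_n=-\log|z_n|$ by Lemma \ref{lem:adjoin}, and set $z=\pm e^{-Z}$, with the sign of $z_n$. As $z=O(e^{-c\re X_j})$, the formula $y_1=\varphi+z$ defines a modification of $\cT_j$, and on it
\[
f^{(j)}=\sum_{k\leq\nu}c_kz^k+O(|z|^{\nu+1}).
\]
Each nonzero term of the sum is a monomial times a function $\pm e^b$. Let $e^L$ be the largest of these monomials, so that $z^\nu=O(|e^L|)$. We claim that the reduction of $e^{-L}f^{(j)}$ vanishes to order less than $\nu$.

If $Z$ introduced a free scale, the monomials are distinct and the order is zero. If $Z$ introduced an ordinary coordinate $y_0$, the reduction on the $y_0$-axis is $p(e^{-y_0})$. Here $p$ is a nonzero polynomial of degree at most $\nu$ with no term of degree $\nu-1$. It is not a multiple of $(w-1)^\nu$, and the claim follows.

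It remains to restore the scales $X_{j+1},\dots,X_h$, in this order. We use part 1 of Lemma \ref{lem:adjoin} for the free ones and part 2 for the tied ones. The result is a modification of $\cT$. On it $f-f^{(j)}=O(|z|^{\nu+1})$, because $Z_n=o(X_{j+1}(p_n))$ if $j<h$. Reductions have not changed, and $e^L$ has become a monomial times some $e^b$. So $\nu$ has decreased.
\end{proof}

\begin{cor}\label{cor:curve}
Let $f_1,\dots,f_k\in\cR$ be scalar functions on a tower of finite dimension. After passing to a subsequence, there is a smooth real curve, defined for large $x$, with these properties as $x\to\infty$.
\begin{enumerate}
\item Each $f_i$ has the same sign as along $p_n$, and is monotone if it tends to zero. If $f_j(p_n)\neq0$, then $f_i/f_j$ has the same limit in $[-\infty,\infty]$ as along $p_n$.
\item Each bounded element of $\cR$ describes a path of finite length, with the same limit as along $p_n$.
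\item Let $S$ be a form plus a bounded element. If $0\neq f_i(p_n)\to0$ and $S=O(|\log|f_i||)$ along $p_n$, then $S'=O(|f_i'/f_i|)$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:mono}, and take the image of a standard curve with $y=0$. The limit of $e^{L+b}$ depends only on the sign of $L$ and on $\bar b(0)$. The other claims follow from \eqref{eq:speeds} and from \eqref{eq:bprime}, which on the real curve holds for every bounded element.
\end{proof}

\section{The Energy Estimate on Long Cylinders}\label{sec:cyl}

In this section we prove Theorem \ref{thm:cyl}. We first show that harmonic necks are described by the functions of Section \ref{sec:curve}. We then turn a sequence of counterexamples into a sequence in a tower, and compute the variation of the energy along the curve from Corollary \ref{cor:curve}.

It is convenient to have global coordinates on the target. Embed $N$ analytically into some $\R^n$ \cite{Morrey}, and let $\Pi$ be the nearest point projection of a thin tubular neighbourhood. The metric $\Pi^*G+|d(\mathrm{id}-\Pi)|^2$ is analytic and invariant under the reflection $2\Pi-\mathrm{id}$, so $N$ is totally geodesic for it. We use this neighbourhood as the target. The energy and tension of maps into $N$ are unchanged, and $\tau_0(u)=\Delta u+\Gamma(u)(du,du)$ with $\Gamma$ analytic.

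\subsection{Harmonic necks}

On $[0,S]\times S^1$ we regard the Cauchy data $U=(u,u_s)$ as a function of $s$ with values in $H^{5/2}(S^1)\times H^{3/2}(S^1)$. The nonlinearity $\cN=-\Gamma(u)(du,du)$ is a holomorphic function of $U$ near any constant $q_0\in N$, with values in $H^{3/2}$. Write $|D|=(-\partial_\theta^2)^{1/2}$, and split $F=F_0+F^\perp$ into its mean over $S^1$ and the rest. Put
\[
\lambda=e^{-S/100},\qquad\sigma=\tfrac1{400},\qquad\omega(s)=|e^{-\sigma s}|+|e^{-\sigma(S-s)}| .
\]
Every $u$ with $\Delta u=F$ can be written uniquely as $u=u_\zeta+\cG F$, where
\begin{align*}
u_\zeta(s)&=q+\nu\lambda\,(s-\tfrac S2)+e^{-s|D|}a+e^{-(S-s)|D|}b,\\
\cG F(s)&=\int_{S/2}^s(s-r)F_0\,dr-\frac1{2|D|}\Big(\int_0^se^{-(s-r)|D|}F^\perp dr+\int_s^Se^{-(r-s)|D|}F^\perp dr\Big).
\end{align*}
The \emph{data} $\zeta=(q,\nu,a,b)$ consist of two vectors $q,\nu$ and two functions $a,b\in H^{5/2}$ of mean zero. Boundary value problems of this type go back to Shilnikov \cite{Shil}.

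\begin{lemma}\label{lem:neck}
There is $r_0>0$ such that for $q_0\in N$, $\norm{\zeta-(q_0,0,0,0)}<r_0$ and large $S$, the map $F\mapsto\cN(u_\zeta+\cG F)$ is a $\frac12$-contraction of the ball $\sup\omega^{-2}\norm{F}_{H^{3/2}}\leq r_0$. Let $u$ be the resulting harmonic map, and put
\[
\mathfrak N(\zeta,S)=\big(U(0),\,U(S),\,E(u)\big).
\]
\begin{enumerate}
\item Near any such real $\zeta$, the map $\mathfrak N$ is a bounded element of $\cR$ for the tower with the free scale $X_1=\log S$ and the tied scale $X_2=S$.
\item The reduction of $U(0)$ depends only on $(q,a)$, and its derivative in $a$ is $(1,-|D|)$ plus a compact operator. The symmetric statement holds for $U(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: complex lengths.} Let $A=2/\sigma$, and let $S$ be complex and large with $\re S\geq2A\log|S|$. We let $s$ run along the polygon with vertices
\[
0,\qquad A\log S,\qquad S-A\log S,\qquad S .
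\]
It passes through $S/2$, the real part of $s$ is non-decreasing along it, and $\int\omega\,|ds|\leq C$. We have $e^{-|\re(s-r)|}\omega(r)\leq\omega(s)$ for all $r$, and $\omega(r)\leq\omega(s)$ for $r$ between $S/2$ and $s$. Hence $\norm F\leq\omega^2$ implies $\norm{\cG F}_{H^{5/2}}\leq C$ and $\norm{d\cG F}_{H^{3/2}}\leq C\omega$. Also $\norm{du_\zeta}_{H^{3/2}}\leq Cr_0\omega$. Since $\cN$ is quadratic in $du$, we get a contraction for small $r_0$. If the three edges are parametrised linearly, the equation is holomorphic in $(\zeta,S)$. So $\mathfrak N$ is bounded and holomorphic.

\emph{Step 2: a class of expansions.} Let $S$ be real and $s'=S-s$. Everything below is holomorphic in $\zeta$, with uniform estimates. Let $\cE$ consist of the functions on $[0,\infty)$ which, for every $M$, are finite sums of terms $s^je^{-ms}c$ with integers $j,m\geq0$, up to $O(e^{-Ms})$. Let $\cE_0$ be the subclass in which $m\geq1$ throughout. Let $\cC$ consist of the functions of $(s,S)$ which, for every $M$, are finite sums of terms
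\[
\lambda^kS^jV(s),\qquad\lambda^kS^jV(s'),\qquad V\in\cE,
\]
with integers $j,k\geq0$, up to $O(e^{-MS})$. This class has three closure properties.

First, $\cC$ is closed under products. In $V(s)W(s')$, expand both factors to order $M$. The product of the remainders is $O(e^{-MS})$. In the other terms use $e^{-ms}=e^{-mS}e^{ms'}$ or the symmetric identity.

Second, $\cC$ is closed under $\cG$. Primitives preserve $\cE$. So do the operators
\[
V\mapsto\int_0^se^{-(s-r)|D|}V\,dr,\qquad V\mapsto\hat V=\int_s^\infty e^{-(r-s)|D|}V\,dr
\]
on functions of mean zero, as one sees by treating the Fourier modes up to $M+1$ separately. The integral from $s$ to $S$ is $\hat V(s)-e^{-s'|D|}\hat V(S)$. Values of elements of $\cE$ at $S$ or $S/2$ expand in the terms $\lambda^kS^j$.

Third, let $U=q+V(s)+W(s')+U_1$, where $V,W\in\cE_0$ have small norm, $U_1\in\cC$ and $U_1=O(\lambda^{1/2})$. Then holomorphic functions of $U$ lie in $\cC$. To see this, use Taylor's formula in $U_1$ and the power series in $(V,W)$. The terms of degree more than $M$ in both $V$ and $W$ are $O(e^{-MS})$. The others form finitely many products of an element of $\cE$ at $s$ and one at $s'$.

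\emph{Step 3: expansion of the solution.} Define $\cG_\infty$ on $[0,\infty)$ by replacing $S$ and $S/2$ by $\infty$. The same contraction solves
\[
F^-=\cN(q+e^{-s|D|}a+\cG_\infty F^-),\qquad F^-=O(e^{-2\sigma s}).
\]
As $\cN$ is quadratic in $du$, repeated substitution improves the decay until $du=O(e^{-s})$. Each further substitution improves the remainder in an expansion of $F^-$ by a factor $e^{-s/2}$. Hence $F^-\in\cE_0$, and the derivative $K^-$ of $\cN$ along this solution lies in $\cE_0$. The operator $1-K^-\cG_\infty$ is invertible on functions that are $O(e^{-2\sigma s})$. By the same substitution argument its inverse preserves $\cE_0$. Define $F^+$ and $K^+$ in the same way from $(q,b)$.

Start with $F=F^-(s)+F^+(s')$. The residual $F-\cN(u_\zeta+\cG F)$ lies in $\cC$ and is $O(\lambda^{1/2})$. Suppose inductively that it is $O(\lambda^{k-1/2})$, with $k\geq1$. Then it equals
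\[
\lambda^k\Big(p(s,S)+\sum_jS^j\big(V_j(s)+W_j(s')\big)\Big)+O(\lambda^{k+1/2})
\]
with a polynomial $p$ and $V_j,W_j\in\cE_0$. Indeed, letting $S\to\infty$ with $s$ or $s'$ fixed shows that the terms of lower order vanish. Adding $\lambda^kH$ to $F$, for $H\in\cC$, changes the residual by
\[
\lambda^k\big(H-(K^-(s)+K^+(s'))\cG H\big)+O(\lambda^{k+1/2}).
\]
The choice $H=-p$ removes $p$ and only alters the $V_j$ and $W_j$. Then $H=-S^j(1-K^-\cG_\infty)^{-1}V_j$ removes $V_j$, and $W_j$ is removed likewise. The residual is now $O(\lambda^{k+1/2})$.

Since $\omega^2\geq\lambda^{1/4}$, these approximations lie in the contraction ball for large $S$, and they approximate the fixed point to every order. Thus
\[
\mathfrak N=\sum_{k\leq M}\lambda^kp_k(\zeta,S)+O(\lambda^M)
\]
for real $S$, with $p_k$ polynomial in $S$. Multiply the remainder by $\lambda^{-M}S^{-J}$, with $J$ large. The result is bounded on the real axis and on the boundary of the domain of Step 1, and it has exponential type. The upper and lower halves of that domain lie in quadrants, so it is bounded throughout by the Phragm\'en--Lindel\"of principle. This proves the first claim.

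The reduction of $U(0)$ is the Cauchy datum of the solution on $[0,\infty)$. The operator $F\mapsto\int_0^\infty e^{-r|D|}F^\perp dr$ is bounded from $L^\infty(H^{3/2})$ to $H^2$, which embeds compactly into $H^{3/2}$. This proves the second claim.
\end{proof}

\subsection{Decomposing a sequence of counterexamples}

Suppose that Theorem \ref{thm:cyl} fails for some $E_*$ and $\eps$. Then there are maps $u=u_n$ of energy at most $E_*+1/n$ with
\[
\delta:=E(u;[-L,L])-E_*-\frac12\int_{-L}^L|\alpha|\,ds>\eps\Big(\int|\alpha|\,ds+R^{1/2}\norm{\tau_0}_{L^2}\Big)+\frac nR .
\]
We mostly omit the index $n$, and we pass to subsequences freely. We have $\delta\leq1/n$ and $R\geq n/\delta$, and the energy outside $[-L,L]\times S^1$ tends to zero. Moreover
\begin{equation}\label{eq:sizes}
\norm{\tau_0}_{L^2}=o(\delta^{3/2}),\qquad\int|\alpha|\,ds=O(\delta),\qquad\sup|\alpha|=O(\delta^{3/2}),
\end{equation}
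where the last bound follows from the first two and \eqref{eq:hopf}. Put $\Lambda=\log(1/\delta)$.

Decompose the cylinder into thick pieces and necks by Theorem \ref{thm:tree}. On each neck we use its own cylindrical coordinates, with $s\in[0,S]$, and the corresponding $\alpha$, $\vartheta$ and $\tau_0$. The $L^2$-norm of the tension is still $o(\delta^{3/2})$. By Lemma \ref{lem:angular}, $\vartheta\leq C\kappa^2$, where
\[
\kappa(s)^2=e^{-\min(s,S-s)}+\int e^{-|s-r|}|\tau_0|^2\,dr\,d\theta .
\]
On a central neck $\alpha$ is controlled by \eqref{eq:sizes}. On any other neck, the Pohozaev identity on the enclosed disc gives
\begin{equation}\label{eq:poho}
|\alpha(s)|\leq Ce^{-s}\delta^{3/2},
\end{equation}
with $s$ measured from the outer circle. There is at least one thick piece, since otherwise $\delta\leq\int_{-L}^L\vartheta\,ds=O(\delta^3)$.

\emph{Smoothing.} Equip the cylinder with a conformal metric of bounded geometry that is cylindrical on the necks and converges on the thick pieces. Away from the boundary, cover it by discs of a small fixed radius with bounded overlap. The map $u$ is bounded in $H^2$ on these discs, so $du$ is small in $L^4$ after rescaling them to unit size. The inverse function theorem in $H^2\cap H_0^1$ gives on each disc a harmonic map whose $H^2$-distance from $u$ is bounded by the local $L^2$-norm of the tension. By interior estimates, the differences of these harmonic maps obey the same bound in every $C^k$ on smaller discs.

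Let $\tilde u$ be their average under a partition of unity. It is bounded in every $C^k$, and its energy on any part of the decomposition is that of $u$ up to $O(\delta^{3/2})$. Its tension is bounded in $C^k$ by the local $L^2$-norm of the tension of $u$. On a neck, $\tilde u_\theta$ solves the linearised equation, so $\tilde u_\theta$ and its derivatives are $O(\kappa)$. The mean $q(s)$ of $\tilde u$ over $S^1$ therefore satisfies
\begin{equation}\label{eq:mean}
|q'|^2\leq C(|\alpha|+\kappa^2),\qquad|q''+\Gamma(q)(q',q')|\leq C\kappa .
\end{equation}
In particular $\norm{d\tilde u}_{C^2}\leq Ce^{-\min(s,S-s)/2}+C\delta^{3/4}$ on each neck. By moving a fixed length of each neck into the adjacent thick pieces, we make the first constant as small as we wish.

\emph{Cutting.} From each neck longer than $30\Lambda$ we remove everything except a part of length $10\Lambda$ next to each adjacent thick piece. This applies in particular to the two necks at the boundary. The new boundary circles are called \emph{free ends}, and we orient the shortened necks towards them. Let $\Sigma$ be the surface that remains. Its necks have lengths $S_j\to\infty$ with $S_j\leq30\Lambda$.

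On the removed parts within $[-L,L]\times S^1$ we have $\int\vartheta\,ds=O(\delta^3)$. Together with \eqref{eq:poho}, this bounds their energy by $\frac12\int_{-L}^L|\alpha|\,ds+O(\delta^{3/2})$. Therefore
\begin{equation}\label{eq:excess}
\delta-O(\delta^{3/2})\leq E(u;\Sigma)-E_*\leq1/n .
\end{equation}

On each neck of $\Sigma$ write $\tilde u=u_\zeta+\cG\Delta\tilde u$. We have $\lambda\geq\delta^{3/10}$ and $\omega^2\geq\delta^{3/40}$. So $\nu\to0$, and $\zeta$ and $\Delta\tilde u$ lie in the balls of Lemma \ref{lem:neck}. The fixed point equation holds up to the tension of $\tilde u$, which is $O(\delta^{4/3}\omega^2)$. Consequently
\begin{equation}\label{eq:compare}
\text{the Cauchy data and energy of $\tilde u$ on the neck are }\mathfrak N(\zeta,S_j)+O(\delta^{4/3}).
\end{equation}
At a free end $\kappa=O(\delta^{3/2})$. So the Cauchy data of $\tilde u$ there are constant in $\theta$ up to $O(\delta^{3/2})$, and $b=O(\delta^{3/2})$ for such a neck.

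\subsection{Variation of the energy}

We identify each thick piece with its limit $P$ by a diffeomorphism $\mathrm{id}+\sum\chi_ip_i$. Here $p_i\in\R^2$ is the displacement of the $i$-th non-central hole, and $\chi_i$ is a cut-off function that equals $1$ near this hole and is supported in a slightly larger disc. Let $\gamma_p$ be the pull-back of the Euclidean metric. Our parameter $\xi$ ranges over a Hilbert space. It consists of the displacements $p$, a map $w\in H^3(P)$ for each thick piece, and data $\zeta_j$ for each neck of $\Sigma$. The maps $\tilde u$ give a convergent sequence $\xi_n\to\xi_\infty$.

Given $\xi$ and $S=(S_j)$, we put the harmonic map $u_j$ from Lemma \ref{lem:neck} on the $j$-th neck. We then define three objects.
\begin{itemize}
\item The \emph{mismatch} $\Xi(\xi,S)$ consists of the tensions $\tau_{\gamma_p}(w)\in H^1(P)$, the jumps of the Cauchy data across the circles $c$ where necks meet thick pieces, and the components $b$ of the necks with a free end.
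\item The \emph{corrected energy} is
\[
f(\xi,S)=\sum_PE(w,\gamma_p)+\sum_jE(u_j)+\sum_c\int_c\langle\partial_{\mathbf n}w,u_j-w\rangle\,d\theta-E_* ,
\]
where $\partial_{\mathbf n}$ is the outward derivative of the thick piece in cylindrical coordinates, and the metric is evaluated at $w$.
\item For a free end $e$, the pair $(q_e,v_e)$ is the mean of the Cauchy data of $u_j$ there.
\end{itemize}
All of these are holomorphic functions of $\xi$ and the $\mathfrak N(\zeta_j,S_j)$.

\begin{lemma}\label{lem:variation}
Along the sequence, $\Xi=O(\delta^{4/3})$ and $\delta/2\leq f\to0$. The one-form
\[
\varpi=df-2\pi\sum_e\langle v_e,dq_e\rangle
\]
in the variables $(\xi,S)$ has norm $O(\delta^{4/3})$.
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{eq:excess} and \eqref{eq:compare}. Note that the derivatives of $\mathfrak N$ are bounded.

Varying $w$ produces a tension term of size $O(\delta^{3/2})$ and the boundary terms $\int_c\langle\partial_{\mathbf n}w,dw\rangle$. The variation of $E(u_j)$ consists of boundary terms and $-\frac12\alpha(u_j)\,dS_j$. The constant $\alpha(u_j)$ is $O(\delta^{4/3})$, by \eqref{eq:sizes}, \eqref{eq:poho} and \eqref{eq:compare}. On each circle $c$ the two boundary terms cancel against the variation of the correction, up to $O(\norm\Xi)$. At a free end the boundary term is $2\pi\langle v_e,dq_e\rangle+O(\delta^{4/3})$.

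The derivative in $p_i$ is an inner variation of the energy, by a vector field that is constant near the $i$-th hole. We may replace $\tilde u$ by $u$, with error $O(\delta^{3/2})$. The hole does not contain the origin, so $u$ is defined on all of it, and we extend the vector field over it as a constant. The inner variation is unchanged, and integration by parts bounds it by $C\norm{\tau_0}_{L^2}$.
\end{proof}

The velocities $v_e$ can be much larger than $\delta$. We now show that in this case the removed part acts like a short spring between its two ends.

\begin{lemma}\label{lem:spring}
Let $J$ be a removed part, of length $|J|$. Either $v_e=O(\delta)$ at each of its free ends, or $J$ has two free ends $e,e'$, the function $D_J=\dist^2(q_e,q_{e'})$ tends to zero, and
\[
v_e=-\frac1{2|J|}\nabla_{q_e}D_J+O(\delta),\qquad v_{e'}=-\frac1{2|J|}\nabla_{q_{e'}}D_J+O(\delta).
\]
\end{lemma}

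\begin{proof}
By \eqref{eq:compare} we may work with the mean $q(s)$ of $\tilde u$. If $J$ is not central, \eqref{eq:poho} and \eqref{eq:mean} give the first alternative. So let $J$ be central, with $|v_e|/\delta\to\infty$ at one free end.

Let $J'$ be the part of $J$ within distance $1/\delta$ of $e$. Since $R\geq n/\delta$, it stays far from the boundary of the cylinder. By \eqref{eq:sizes}, $\int_{J'}\kappa^2ds=o(\delta^3)$, and hence $\int_{J'}\kappa\,ds=o(\delta)$. By \eqref{eq:mean}, $|q'|=(1+o(1))|v_e|$ on $J'$, and then $|J'||v_e|^2=O(\delta)$. Thus $|J'|=o(1/\delta)$. So $J'=J$, both ends are free, and the length of $q$ on $J$ is $O(\delta/|v_e|)=o(1)$.

Parametrise $q$ and the short geodesic with the same endpoints linearly over $[0,1]$. Their difference $z$ vanishes at the endpoints and satisfies
\[
|z''|\leq o(1)(|z|+|z'|)+C|J|^2\kappa .
\]
Hence $|z'|\leq C|J|\int_J\kappa\,ds=o(\delta|J|)$, which gives the formulae.
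\end{proof}

\subsection{Proof of the energy estimate}

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
\emph{Step 1: a tower for the neck lengths.} Repeated use of part 1 of Lemma \ref{lem:adjoin} gives sequences $1\ll Z_1\ll\dots\ll Z_k$ such that each $S_j$ is a linear combination of them plus a convergent sequence. Start from a tower of height $0$ with one ordinary coordinate for each of these convergent sequences. For $i=1,\dots,k$ in turn, adjoin $\log Z_i$ by part 1 of that lemma, and apply part 2 to $Z_i$. In the resulting tower each $S_j$ is a form in tied scales plus a bounded element. Factoring out its leading term shows that $\log S_j$ is also a form plus a bounded element. All scales are $O(\Lambda)$ along the sequence.

Add $\xi-\xi_\infty$ to the ordinary coordinates. By Lemmas \ref{lem:neck} and \ref{lem:pullback}, the maps $\mathfrak N(\zeta_j,S_j)$ and their derivatives are bounded elements of $\cR$. Hence so are $\Xi$, $f$, $q_e$, $v_e$, $D_J$ and $\varpi$.

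\emph{Step 2: reduction to finite dimensions.} By Lemma \ref{lem:neck}, up to compact operators the derivative of $\bar\Xi$ in $\xi$ has the components
\[
\Delta\dot w\ \text{ on }P,\qquad\dot w-\dot a\ \text{ and }\ \partial_{\mathbf n}\dot w+|D|\dot a\ \text{ on }c,\qquad\dot b\ \text{ at free ends}.
\]
Here $\dot a$ stands for the variation of whichever of $a,b$ belongs to the circle $c$. The boundary condition $\partial_{\mathbf n}+|D|$ is elliptic for $\Delta$, because the Dirichlet-to-Neumann map of $P$ is $|D|$ up to a compact operator. So the derivative has a kernel of finite dimension and closed range.

Let $H$ be the orthogonal projection of $\Xi$ onto this range, and let $y_1$ be the component of $\xi-\xi_\infty$ orthogonal to the kernel. Since $H=O(\delta^{4/3})$ and all scales are $O(\Lambda)$, Lemma \ref{lem:ift} applies. It gives a tower of finite dimension. Along its sequence $\xi_n$ has moved by $O(\delta^{4/3})$ and $S$ is unchanged. As derivatives in $\xi$ are bounded, Lemmas \ref{lem:variation} and \ref{lem:spring} remain valid, with $f\geq\delta/3$.

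\emph{Step 3: integration along a curve.} Adjoin the sequence $\log\delta$, so that all powers of $\delta$ become elements of $\cR$. For each $J$ in the second case of Lemma \ref{lem:spring}, adjoin $k_J=\pi/|J|\to0$ as an ordinary coordinate. We can then write
\[
df=-\sum_Jk_J\,dD_J+\sum_e\langle r_e,dq_e\rangle+\varpi ,
\]
where $r_e\in\cR$ and $r_e=O(\delta)$ along the sequence. Apply Corollary \ref{cor:curve} to
\[
f,\quad\delta,\quad\delta^2,\quad\delta^{8/3},\quad k_J,\quad D_J,\quad|r_e|^2,\quad\norm\varpi^2 ,
\]
with the squared norms extended complex bilinearly. Along the resulting curve $\delta$ decreases to zero, $f\to0$, and
\[
f\geq\delta/4,\qquad r_e=O(\delta),\qquad\varpi=O(\delta^{4/3}),\qquad S_j'=O(|\delta'|/\delta).
\]
Furthermore $k_J>0$, while $D_J$ is nonnegative, monotone and tends to zero. So $-k_JD_J'\geq0$, and
\[
f'\geq-C\delta\sum_e|q_e'|-C\delta^{4/3}\norm{\xi'}-C\delta^{1/3}|\delta'| .
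\]
The paths $q_e$ and $\xi$ have finite length. Integrating from $x$ to $\infty$ therefore gives $f(x)\leq o(\delta(x))$. This contradicts $f\geq\delta/4$.
\end{proof}

\appendix
\section{Appendix}

We record three standard facts in the form used above.

\begin{lemma}[Collar lemma, see e.g.\ \cite{RTnonpos}]\label{lem:collar}
A simple closed geodesic of small length $\ell$ in a closed hyperbolic surface has a neighbourhood isometric to $(-X,X)\times S^1$ with the metric $\rho^2(ds^2+d\theta^2)$, where
\[
\rho(s)=\frac\ell{2\pi\cos(\ell s/2\pi)},\qquad X=\frac{2\pi}\ell\Big(\frac\pi2-\arctan\sinh\frac\ell2\Big).
\]
In particular $|\partial_s(1/\rho)|\leq1$ and $|\nabla\rho|_g\leq\rho$, and $1/\pi\leq\rho\leq1$ at the ends.
\end{lemma}

\begin{lemma}[{Decay of angular energy, \cite[Lemma 2.3]{RR}, see also \cite{HRT}}]\label{lem:angular}
There is $\eps_0=\eps_0(N)>0$ with the following property. Let $u:[-X,X]\times S^1\to N$ have energy at most $E_0$. Let $\cA$ be the set of $s$ with $|s|\geq X-1$ or $E(u;[s-1,s+1])\geq\eps_0$. If $\dist(s,\cA)\geq1$, then
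\[
\vartheta(s)\leq CE_0e^{-\dist(s,\cA)}+C\int e^{-|s-r|}|\tau_0|^2\,dr\,d\theta .
\]
\end{lemma}

The last statement is the decomposition of the domain in the usual bubble tree construction, in which thick pieces with constant limit are allowed. See \cite{DT,Parker}, and \cite[Theorems 1.5 and 1.9]{HRT} for long cylinders.

\begin{thm}\label{thm:tree}
Let $u_n:[-X_n,X_n]\times S^1\to N$ have bounded energy and $\norm{\tau_0}_{L^2}\to0$. Suppose that the energy within distance $R_n\to\infty$ of the boundary tends to zero. View the cylinders as annuli in $\mathbb C$ by means of $e^{s+i\theta}$. After passing to a subsequence, a fixed number of round circles cuts them into alternating \emph{thick pieces} and \emph{necks}, as follows.
\begin{enumerate}
\item Up to a similarity, a thick piece is a fixed closed disc with finitely many open discs, its \emph{holes}, removed. The holes have fixed radii and converge to interior discs with disjoint closures. The maps are bounded in $H^2$ on a neighbourhood of each thick piece.
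\item A neck is a concentric annulus, conformal to $[0,S_n]\times S^1$ with $S_n\to\infty$. Each subcylinder of length $2$ has energy less than $\eps_0$. The two boundary circles belong to necks of length at least $R_n/2$.
\item Each circle is either \emph{central}, meaning centred at the origin, or has radius less than half the distance from its centre to the origin.
\end{enumerate}
\end{thm}

\begin{thebibliography}{99}\small
\bibitem{BM} E. Bierstone and P. Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} 67 (1988).
\bibitem{DLL} W. Ding, J. Li and Q. Liu. Evolution of minimal torus in Riemannian manifolds. \emph{Invent. Math.} 165 (2006).
\bibitem{DT} W. Ding and G. Tian. Energy identity for a class of approximate harmonic maps from surfaces. \emph{Comm. Anal. Geom.} 3 (1995).
\bibitem{ES} J. Eells and J. H. Sampson. Harmonic mappings of Riemannian manifolds. \emph{Amer. J. Math.} 86 (1964).
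\bibitem{Huxol} T. Huxol. Limiting behaviour of the Teichm\"uller harmonic map flow. arXiv:1711.08844.
\bibitem{HRT} T. Huxol, M. Rupflin and P. M. Topping. Refined asymptotics of the Teichm\"uller harmonic map flow into general targets. arXiv:1502.05791.
\bibitem{Il} Yu. Ilyashenko. \emph{Finiteness theorems for limit cycles}. Amer. Math. Soc., 1991.
\bibitem{KRS} T. Kaiser, J.-P. Rolin and P. Speissegger. Transition maps at non-resonant hyperbolic singularities are o-minimal. \emph{J. Reine Angew. Math.} 636 (2009).
\bibitem{LR} J.-M. Lion and J.-P. Rolin. Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles. \emph{Ann. Inst. Fourier} 47 (1997).
\bibitem{Morrey} C. B. Morrey. The analytic embedding of abstract real-analytic manifolds. \emph{Ann. of Math.} 68 (1958).
\bibitem{OAI} OpenAI. Uniform bounds for planar polynomial limit cycles. Preprint, 2026, github.com/openai/math.
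\bibitem{Parker} T. H. Parker. Bubble tree convergence for harmonic maps. \emph{J. Differential Geom.} 44 (1996).
\bibitem{RR} C. Robertson and M. Rupflin. Finite-time degeneration for variants of Teichm\"uller harmonic map flow. \emph{J. London Math. Soc.} 102 (2020). arXiv:1807.06363.
\bibitem{RS} J.-P. Rolin and T. Servi. Quantifier elimination and rectilinearization theorem for generalized quasianalytic algebras. \emph{Proc. London Math. Soc.} 110 (2015).
\bibitem{Rexist} M. Rupflin. Flowing maps to minimal surfaces: existence and uniqueness of solutions. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014).
\bibitem{Rloj} M. Rupflin. \L ojasiewicz inequalities for almost harmonic maps near simple bubble trees. arXiv:2101.05527.
\bibitem{Rlow} M. Rupflin. Low energy levels of harmonic maps into analytic manifolds. arXiv:2303.00389.
\bibitem{RT} M. Rupflin and P. M. Topping. Flowing maps to minimal surfaces. \emph{Amer. J. Math.} 138 (2016).
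\bibitem{RTnonpos} M. Rupflin and P. M. Topping. Teichm\"uller harmonic map flow into nonpositively curved targets. \emph{J. Differential Geom.} 108 (2018). arXiv:1403.3195.
\bibitem{RTglobal} M. Rupflin and P. M. Topping. Global weak solutions of the Teichm\"uller harmonic map flow into general targets. \emph{Anal. PDE} 12 (2019). arXiv:1709.01881.
\bibitem{RTZ} M. Rupflin, P. M. Topping and M. Zhu. Asymptotics of the Teichm\"uller harmonic map flow. \emph{Adv. Math.} 244 (2013).
\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward. Topping's conjecture for solutions of harmonic map flow with isolated bubbles. arXiv:2610.13746.
\bibitem{Shil} L. P. Shilnikov. On a Poincar\'e--Birkhoff problem. \emph{Math. USSR-Sb.} 3 (1967).
\bibitem{Simon} L. Simon. Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. \emph{Ann. of Math.} 118 (1983).
\bibitem{Sp} P. Speissegger. Quasianalytic Ilyashenko algebras. arXiv:1606.02751.
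\bibitem{Struwe} M. Struwe. On the evolution of harmonic mappings of Riemannian surfaces. \emph{Comment. Math. Helv.} 60 (1985).
\bibitem{Topping} P. M. Topping. Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow. \emph{Ann. of Math.} 159 (2004).
\bibitem{Twind} P. M. Topping. Winding behaviour of finite-time singularities of the harmonic map heat flow. \emph{Math. Z.} 247 (2004).
\bibitem{Waldron} A. Waldron. \L ojasiewicz inequalities for maps of the 2-sphere. arXiv:2312.16686.
\end{thebibliography}

\end{document}
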